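# Quantization of singular complex Lagrangian subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Agnolo and Schapira proved that every smooth Lagrangian submanifold of a complex symplectic manifold carries a simple holonomic deformation-quantization module twisted by half-forms. We extend this to $\mathbb Q$-Gorenstein Lagrangian subvarieties with at most double points in codimension one. This follows from a necessary and sufficient criterion: for half-forms with finite local monodromy, the only obstruction to extending the quantization across the singularities is of first order in $\hbar$. The proof uses reduction modulo $p$.

## 1. Introduction

Let $X$ be a complex symplectic manifold of dimension $2n$. Let $\mathsf W$ be its algebroid of WKB operators [PS], with the usual Gevrey growth conditions. Let $\Lambda\subset X$ be a reduced analytic Lagrangian subvariety. A module is *simple* along $\Lambda$ if it locally has a lattice $N$ such that $N/\hbar N$ is an invertible $\mathcal O_\Lambda$-module. Codimensions of subsets of $\Lambda$ are taken in $\Lambda$.

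### Known results

For **smooth** $\Lambda$, D'Agnolo and Schapira [DS, Theorem 9.1] constructed a good simple module twisted by half-forms, following Kashiwara's result for contact manifolds [Ka]. For arbitrary formal quantizations, the quantizable line bundles and vector bundles on smooth Lagrangians were determined in [BGKP] and [BC]. Pridham [Pr] quantized derived Lagrangians formally, but a subvariety of $X$ is a derived Lagrangian only if it is smooth.

For **singular** $\Lambda$, the main general result is the codimension-three theorem of Kashiwara and Vilonen [KV]: holonomic microdifferential modules with a lattice extend across subsets of codimension at least three. Extension from the smooth locus is also used for nilpotent orbits, under codimension hypotheses [LY, Yu], and by Maulik, Shen and Yin for sheaves arising from Lagrangian fibrations [MSY, §3]. Normal forms and obstruction classes for singular integrable systems are studied in [CV, GS]. Necessary conditions on Chern characters are given in [Ba].

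To my knowledge, for $n\ge2$ there was no general existence theorem or criterion allowing singularities in codimension one or two, even for formal quantization.

### New results

Throughout we assume:

> **(D)** $\Lambda$ has multiplicity at most $2$ outside a subset of codimension $2$.

This holds for all normal $\Lambda$. It also allows nodes, cusps, tacnodes and higher double points along divisors.

Call $\Lambda$ *$\mathbb Q$-Gorenstein* if it satisfies Serre's condition $S_2$ and some reflexive power $\omega^{[m]}$ of its dualizing sheaf is invertible. Choose $2m$-th roots of the transition functions of $\omega^{[m]}$. Their coboundary is a $\mathbb C^\times$-valued $2$-cocycle, which defines a twist $\mathbb C_{\sqrt\omega}$ on $\Lambda$. For smooth $\Lambda$ this is the twist of [DS].

**Theorem A.** *Let $\Lambda$ be a $\mathbb Q$-Gorenstein Lagrangian subvariety satisfying (D). There is a good holonomic $\mathsf W|_\Lambda\otimes\mathbb C_{\sqrt\omega}$-module with support $\Lambda$ which is simple at every Cohen–Macaulay point of $\Lambda$.*

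The module is thus simple outside codimension three, and simple everywhere if $\Lambda$ is Gorenstein. For smooth $\Lambda$ this is the theorem of [DS].

**Corollary.** *Suppose that $\Lambda$ satisfies (D) and that its ideal is generated by $f_1,\dots,f_n$. Then locally there are $F_i\in\mathcal W(0)$ with symbols $f_i$ such that $[F_i,F_j]\in\hbar\sum_l\mathcal W(0)F_l$.*

Theorem A follows from a criterion which needs no Gorenstein hypothesis. In §2 we define an open set $j:\Lambda^\circ\hookrightarrow\Lambda$ containing the smooth locus, with complement of codimension at least two. We extend the module of [DS] canonically to a twisted simple module $\mathcal L$ on $\Lambda^\circ$. It has a lattice $\mathcal L(0)$ with reduction $\omega^{1/2}$.

Let $\ell$ be a rank one $\mathbb C$-local system on $\Lambda^\circ$, twisted so that $\mathcal L_\ell=\mathcal L\otimes\ell$ is untwisted. Assume that $\ell^{\otimes2}$ has finite monodromy near each point of $\Lambda$. Put
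$$\mathcal F=j_*(\omega^{1/2}\otimes\ell).$$
We say that $\mathcal F$ *deforms to first order* if it is the reduction of a $\mathcal W(0)/\hbar^2$-module which is flat over $\mathbb C[\hbar]/\hbar^2$.

**Theorem B.** *Assume (D). Then $\mathcal F$ is coherent, and the following are equivalent.*

1. *$\mathcal L_\ell$ extends to a holonomic module supported on $\Lambda$.*
2. *Outside a subset of codimension three, $\mathcal F$ locally deforms to first order.*

*If they hold, $j_*\mathcal L_\ell$ is a good holonomic module. Wherever $\mathcal F$ is Cohen–Macaulay, $j_*\mathcal L_\ell(0)$ is a lattice with reduction $\mathcal F$.*

Both theorems also hold for Legendrian subvarieties of contact manifolds and microdifferential modules.

The obstruction in Theorem B is a residue $\epsilon$, and we prove that it is always a nonnegative rational number. In §6 we compute it for cones. The computation shows that condition (2) can fail and that the $\mathbb Q$-Gorenstein hypothesis cannot be dropped from Theorem A. We do not treat points of multiplicity at least three in codimension one, or infinite local monodromy.

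### Method

Finite projections, as in [SKK, KV], reduce the problem to vector bundles on a punctured surface. Modulo $p$, the WKB series become polynomials. They define a family over the projective $\hbar$-line whose fibre at infinity is a Frobenius pull-back. The obstruction modulo $p$ is a length $\delta$. We show that $\delta\equiv-\epsilon\pmod p$, and that $\delta=(p^2-1)\epsilon'$ with $\epsilon'\in\mathbb Q$ independent of $p$. Hence $\epsilon=0$ forces $\delta=0$.

The family is modelled on the Cartier transform [OV] and on twistor quantization [BKTV]. The comparison of Chern numbers is inspired by [LSZ, La]. Reduction modulo $p$ is used to quantize Lagrangians in [Ko, Do].

## 2. Quantization in codimension one

### 2.1. Quoted results

We first take $\Lambda$ Legendrian. In a Darboux chart the contact form is $dt+\sum\xi_idx_i$. Let $\mathcal E$ be the ring of microdifferential operators and put $\hbar=\partial_t^{-1}$. Then $\mathcal W$ is the commutant of $\hbar$.

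Write $\pi$ for the projection to $x$-space and $\varphi=-t|_\Lambda$. Let $\mathcal A\subset\mathcal O[[\hbar]]$ be the sheaf of series $\sum a_r(x)\hbar^r$ which locally satisfy $|a_r|\le C^{r+1}r!$. We use the following results.

**(Q1)** [Ka], [DS, Theorem 6.1 and its proof]. A smooth Legendrian carries a twisted simple module $\mathcal L$ with a lattice $\mathcal L(0)$ reducing to $\omega^{1/2}$. Where $\pi|_\Lambda$ is étale, $\mathcal L(0)=\mathcal A\sqrt{dx}$. There $\hbar\partial_i$ acts as $\hbar\partial_i+\partial_i\varphi$, and $t$ acts as $\hbar^2\partial_\hbar-\varphi+c_0\hbar$ for a constant $c_0$.

**(Q2)** [SKK, Ch. II, §3.5], [KV, §4]. If a coherent $\mathcal E(0)$- or $\mathcal W(0)$-module has support finite over $x$-space, its direct image is $\mathcal A$-coherent. A coherent $\mathcal E(0)$-module with support finite over $(x,\xi)$-space is $\mathcal W(0)$-coherent.

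**(Q3)** [KV, Theorem 1.9]. Let a locally free $\mathcal A$-module of finite rank be given outside an analytic subset of codimension at least two. If its completion extends to a locally free $\mathcal O[[\hbar]]$-module, then it extends to a locally free $\mathcal A$-module.

**(Q4)** [KV, Theorem 1.2 and §2]. A holonomic $\mathcal E$-module with a lattice extends across any analytic subset of $\Lambda$ of codimension at least three. A holonomic module equals the direct image of its restriction to the complement of a subset of codimension two. If it is generically simple, it is regular, and so has a canonical global lattice [KK, Theorem 5.1.6].

### 2.2. A normal form

**Lemma 2.1.** *Near any point of $\Lambda$, after a linear symplectic change of $(x,\xi)$, the map $\pi:\Lambda\to\Omega\subset\mathbb C^n$ is finite and has the following property. Outside an analytic subset $Z\subset\Omega$ of codimension at least two, $\pi_*\mathcal O_\Lambda$ is locally a product of copies of $\mathcal O$ and of factors*
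$$\mathcal O[\zeta]/(\zeta^2-y^k),\qquad \varphi=\varphi_0+w,\qquad w=\tfrac{2}{k+2}\,y\zeta,\tag{2.1}$$
*where $k\ge1$, $y,\varphi_0\in\mathcal O$, and $dy\neq0$.*

*Proof.* The tangent cones of $\Lambda$ lie in the contact hyperplanes. The group $Sp_{2n}$ is transitive on $\mathbb P^{2n-1}$ and on the Lagrangian Grassmannian. By generic transversality, a very general Lagrangian plane therefore has two properties.

First, it meets trivially the tangent cones at the given point and at a countable dense subset of the singular locus. At these points the local degree of $\pi$ equals the multiplicity. Second, the ramification divisor on the smooth locus is reduced. So $\pi$ is finite, and has local degree at most two outside codimension two.

The function $\varphi$ generically separates the sheets, because $\xi_i=\partial_i\varphi$. Let $Z$ be the union of the image of the points of local degree at least three and the singular locus of the reduced discriminant of $\varphi$.

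At a point of local degree two not over $Z$, put $\varphi_0=\frac12\operatorname{Tr}\varphi$ and $w=\varphi-\varphi_0$. Then $w^2=(\frac2{k+2})^2y^{k+2}$ for a coordinate $y$ and some $k\ge-1$. Hence $\xi_i=\partial_i\varphi_0+\zeta\,\partial_iy$ with $\zeta^2=y^k$, and $\mathcal O_\Lambda=\mathcal O[\zeta]$. Since $\zeta$ has trace zero, it vanishes at the point, so $k\ge1$. ∎

A change of the variables $(x,t)$ turns (2.1) into
$$\Lambda_k=\{\xi_1^2=x_1^k,\ \ \xi_2=\dots=\xi_n=0,\ \ t=-\tfrac2{k+2}x_1\xi_1\}.$$
Let $\Lambda^\circ$ be the set of points where $\Lambda$ is contactomorphic to some $\Lambda_k$. Note that $\Lambda_1$ is smooth.

The symplectic case reduces to the contact case. By [DK, Proposition 2.5.3], a Lagrangian subvariety lifts homeomorphically to a Legendrian subvariety of a contactification of a neighbourhood. The lift does not increase multiplicities. By (2.1) it is an isomorphism in codimension one, and hence everywhere if the Lagrangian is $S_2$. As in [DS], we pass from $\mathcal E$-modules to $\mathcal W$-modules by restriction of scalars, using (Q2).

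### 2.3. The Bessel lattice

Put
$$P_\nu(T)=\sum_{i\ge0}\frac{(\frac12-\nu)_i(\frac12+\nu)_i}{i!}\,(T/2)^i=P_{-\nu}(T).$$
This is the series in the asymptotic expansion of the Bessel function $I_\nu(1/T)$. We use three classical facts [Wa].

- **(B1)** $P_{\nu-1}=P_\nu+(\nu-\frac12)TP_\nu-T^2P_\nu'$.
- **(B2)** $P_\nu(T)P_{\nu-1}(-T)+P_\nu(-T)P_{\nu-1}(T)=2$.
- **(B3)** For an integer $q\ge0$, the series $P_{q+1/2}$ is an integer polynomial of degree $q$. If $\vartheta_q(T)=T^qP_{q+1/2}(1/T)$, the odd part of $\vartheta_q(T)e^T$ is divisible by $T^{2q+1}$.

On a factor (2.1), the sheaf $\omega^{1/2}$ is generated by $f=(dx/\zeta)^{1/2}$. Set
$$\psi_1=f\,P_\nu(\hbar/w),\qquad \psi_2=\zeta f\,P_{\nu-1}(\hbar/w),\qquad \nu=\tfrac1{k+2}.\tag{2.2}$$
These are Gevrey series on $y\ne0$. By (B1), applied to $\nu$ and to $1-\nu$,
$$(\hbar d+d\varphi)\psi_1=\psi_1\,d\varphi_0+\psi_2\,dy,\qquad(\hbar d+d\varphi)\psi_2=\psi_2\,d\varphi_0+y^k\psi_1\,dy.\tag{2.3}$$

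**Lemma 2.2.** *Let $\Lambda=\Lambda_k$, $y=x_1$ and $\zeta=\xi_1$. Let $\mathcal G$ be the direct image of $\mathcal L(0)|_{y\ne0}$. There is exactly one coherent $\mathcal E(0)$-submodule $N\subset\mathcal G$ for which the symbol map induces an isomorphism $N/\hbar N\simeq\mathcal O_\Lambda f$. The $\mathcal A$-module $\pi_*N$ has basis $\psi_1,\psi_2$.*

*Proof.* Consider the operators
$$H_1=\hbar\partial_y^2-\hbar^{-1}y^k,\qquad H_2=\hbar^{-1}t+\tfrac2{k+2}y\partial_y+c,$$
with the constant $c$ chosen so that $H_2f=0$. By (Q1),
$$H_1(\hbar^rgf)\equiv\hbar^r(2\zeta\partial_yg)f,\qquad H_2(\hbar^rgf)\equiv\hbar^r\bigl(rg+\tfrac2{k+2}y\partial_yg\bigr)f\pmod{\hbar^{r+1}}.\tag{2.4}$$

*Existence.* The operators $\hbar H_1,\hbar H_2,\hbar\partial_2,\dots,\hbar\partial_n$ kill $\psi_1$, and their symbols generate the ideal of $\Lambda$. Let $N$ be the quotient of $\mathcal E(0)$ by the left ideal they generate. The map $N\to\mathcal G$ sending $1$ to $\psi_1$ is injective modulo $\hbar$. Since $\mathcal G$ has no $\hbar$-torsion, its kernel lies in $\bigcap\hbar^rN=0$. The statement about the basis follows from (Q2) and Nakayama's lemma.

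*Uniqueness.* Let $N'$ be another such module. It is stable under $H_1$ and $H_2$, and $N'\cap\hbar^r\mathcal G=\hbar^rN'$. Suppose that $v\in N'$ satisfies $v\equiv\psi_1+\hbar^rgf$ modulo $\hbar^{r+1}$, with $r\ge1$. By (2.4), both $\zeta\partial_yg$ and $rg+\frac2{k+2}y\partial_yg$ lie in $\mathcal O_\Lambda$.

Expand $g$ in the monomials $y^i$ and $y^i\zeta$, for $i\in\mathbb Z$. They are weight vectors for $\frac2{k+2}y\partial_y$, and those in $\mathcal O_\Lambda$ have nonnegative weight. The second condition gives $g\equiv g_*$ modulo $\mathcal O_\Lambda$, with $g_*$ of weight $-r$. Then $\zeta\partial_yg_*$ lies in $\mathcal O_\Lambda$ and has weight $-r+\frac{k-2}{k+2}<0$. So $g_*=0$, and we can correct $v$ to agree with $\psi_1$ modulo $\hbar^{r+1}$.

Now write $\psi_1$ in an $\mathcal A$-basis of $\pi_*N'$. We have shown that every $\hbar$-coefficient of its coordinates is holomorphic across $y=0$. The Gevrey bounds extend by the maximum principle. Hence $\psi_1\in N'$, and $N'=N$ by Nakayama's lemma. ∎

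By uniqueness these modules glue. This defines $\mathcal L(0)$ and $\mathcal L$ on $\Lambda^\circ$.

Now work in the setting of Lemma 2.1 and trivialize $\ell^{\otimes2m}$ for some $m$. Then $\tau=(dx)^m$ is a section of $\mathcal F^{\otimes2m}$ on $\Lambda^\circ$. Put $V=\pi_*\mathcal F$. By (Q1) and Lemma 2.2, the $\mathcal A$-module $\pi_*\mathcal L_\ell(0)$ is locally free on $\Omega\setminus Z$. A basis consists of $\tau^{1/2m}$ in each factor $\mathcal O$ and of $\psi_1,\psi_2$ in each factor (2.1).

The sheaf $V$ is coherent. Indeed, by Grauert–Remmert there is a finite normal Galois cover of $\Omega$ on which the sheets of $\pi$ and the roots $\tau^{1/2m}$ are single-valued. Choose one root on each sheet. Sections of $V$ then become Galois-equivariant tuples of meromorphic functions. Membership in $V$ is expressed by lower bounds on the orders, along finitely many divisors, of constant linear combinations of the entries (see §4.5). Such conditions define a coherent sheaf. Being the direct image of a vector bundle on $\Omega\setminus Z$, the sheaf $V$ is reflexive.

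## 3. The algebraic problem on a surface

Let $A$ be one of the following rings in $x_1,x_2$: formal power series over an algebraically closed field $\Bbbk$, convergent series $\mathbb C\{x\}$, or algebraic series $\mathbb C\langle x\rangle$. Let $\mathfrak m=(x_1,x_2)$ and $U=\operatorname{Spec}A\setminus\{\mathfrak m\}$.

**Definition.** A *datum* over $A$ consists of:

- a finite free $A$-algebra $B$ of rank $d$, with discriminant $\gamma\ne0$;
- an element $\varphi\in B$;
- a $B$-module $V$ which is finite free over $A$ and is an invertible $B$-module over $U$;
- a section $\tau$ of $V^{\otimes_B2m}$ over $U$.

We require that, étale locally on $U$, the algebra $B$ be a product of factors of two kinds. A *simple factor* is $\mathcal O$, with $\tau$ a generator. A *double factor* has the form (2.1), with $\tau=\zeta^mf^{2m}$ for a generator $f$ of $V$. We no longer require $dy\neq0$. In characteristic $p$ we assume that $p$ is large compared with $m$ and the integers $k$.

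The elements $\xi_i=\partial_i\varphi$ lie in $B$, as one sees in each factor. Let $\theta_i$ be their matrices in a basis of $V$. Give $V[1/\gamma]$ the connection $\partial^\tau$ for which $\tau$ is flat, and put $\nabla_i=\hbar\partial_i^\tau+\theta_i$.

Let $M_r\subset V[1/\gamma][\hbar]/\hbar^r$ be the locally free $\mathcal O_U[\hbar]/\hbar^r$-module spanned by $V$ in the simple factors and by (2.2) in the double factors. In characteristic $p$ we take $r\le p$. This is well defined. At a zero of $y$, the integer $k$ is determined, and $y,\zeta,f$ are determined up to roots of unity. By (2.3), $M_r$ is stable under the $\nabla_i$.

We have $M_1=V|_U$. Suppose that $M_r$ is free. The connecting map of $0\to V\to M_{r+1}\to M_r\to0$ then factors through an $A$-linear map
$$o_r:V\to H^1(U,V).$$
It commutes with the $\theta_i$, and it vanishes if and only if $M_{r+1}$ is free.

Compute $H^1(U,\mathcal O)$ with the ordered cover $\{x_1\ne0\},\{x_2\ne0\}$. Let $\operatorname{Res}$ be the coefficient of $1/x_1x_2$. Define
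$$\epsilon=\tfrac12\operatorname{Res}\operatorname{tr}\bigl((\partial_1\theta_2-\partial_2\theta_1)\,o_1\bigr)\in\Bbbk.\tag{3.1}$$
Since $o_1$ commutes with $\theta_i$, every matrix $a$ satisfies
$$\operatorname{tr}([\theta_i,a]\,o_1)=0.\tag{3.2}$$
In particular, $\epsilon$ does not depend on the basis.

**Theorem C.** *For a datum over $\mathbb C\{x\}$, the number $\epsilon$ is rational and nonnegative. It vanishes if and only if all the $M_r$ are free.*

The following lemma will be used both in characteristic $0$ and in characteristic $p$.

**Lemma 3.1.** *Let $N$ be a finitely generated $A[\hbar]/\hbar^2$-module, flat over $\Bbbk[\hbar]/\hbar^2$. Suppose that it extends $M_2$ together with the operators $\nabla_i$, and that $N/\hbar N\to V$ is injective with cokernel $Q$. Then $\operatorname{length}Q=-\epsilon$ in $\Bbbk$.*

*Proof.* Take a free resolution
$$0\to L_1\xrightarrow{\beta}L_0\xrightarrow{\alpha}V\to Q\to0.$$
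Let $\iota:V\to H^1(U,L_1)$ be the connecting map on $U$. Then $\iota\alpha=0$ and $\beta\iota=0$. So $\operatorname{tr}(Y\iota)=0$ whenever the matrix $Y$ has $\alpha$ as a left factor or $\beta$ as a right factor. We also have $\partial_i\alpha\,\beta=-\alpha\,\partial_i\beta$. Put
$$I=\operatorname{Res}\operatorname{tr}\bigl((\partial_1\alpha\,\partial_2\beta-\partial_2\alpha\,\partial_1\beta)\,\iota\bigr).$$

These relations show that $I$ is independent of the bases. It is additive for block triangular resolutions, and it vanishes for split exact complexes. For the Koszul resolution of $\Bbbk$ we have $\alpha=(x_1,x_2)$, $\beta=(-x_2,x_1)^T$ and $\iota=1/x_1x_2$, so $I=-2$. The horseshoe lemma and induction give
$$I=-2\operatorname{length}Q.$$

By flatness, $N=\operatorname{coker}(\beta+\hbar\beta')$ for some matrix $\beta'$. Then $o_1=-\alpha\beta'\iota$. Lift $\nabla_i$ to operators $\hbar\partial_i+\theta_i^s+\hbar a_i^s$ on $L_s[\hbar]/\hbar^2$, for $s=0,1$. We get
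$$\theta_i\alpha=\alpha\theta_i^0,\qquad\theta_i^1\iota=\iota\theta_i,\qquad\partial_i\beta=\beta'\theta_i^1-\theta_i^0\beta'+\beta a_i^1-a_i^0\beta.$$
Substitute the last formula into $I$. The terms containing $a_i^s$ have trace zero. Therefore
$$\begin{aligned}\operatorname{tr}(\partial_1\alpha\,\partial_2\beta\,\iota)&=\operatorname{tr}\bigl((\theta_2\,\partial_1\alpha-\partial_1\alpha\,\theta_2^0)\beta'\iota\bigr)\\&=\operatorname{tr}\bigl((\alpha\,\partial_1\theta_2^0-\partial_1\theta_2\,\alpha)\beta'\iota\bigr)=\operatorname{tr}(\partial_1\theta_2\,o_1).\end{aligned}$$
Exchanging the indices and subtracting gives $I=2\epsilon$. ∎

## 4. Proof of Theorem C

If all the $M_r$ are free, then $o_1=0$ and $\epsilon=0$. Otherwise let $r_0$ be the first index with $o_{r_0}\ne0$. We must prove that $\epsilon\in\mathbb Q_{>0}$.

### 4.1. Algebraization

Consider the datum, a finite set of étale charts, the bundles $M_1,\dots,M_{r_0+1}$ with their local bases, a global basis of $M_{r_0}$, and cocycles for $o_1$ and $o_{r_0}$. All these are defined over a finitely generated $\mathbb C[x]$-subalgebra $A'\subset\mathbb C\{x\}$. None of their definitions involves a derivative.

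By Artin approximation [Ar], there are $\mathbb C[x]$-homomorphisms $A'\to\mathbb C\langle x\rangle$ which are arbitrarily close to the inclusion in the $\mathfrak m$-adic topology. For a close approximation, the discriminant stays nonzero, so base change gives a datum. The classes $o_1$ and $o_{r_0}$ are unchanged, because their cocycles have fixed denominators $(x_1x_2)^c$.

The matrices $\theta_i$ are rational expressions in the structure constants and their first derivatives, with denominator a power of $\gamma$. They therefore converge, and $\epsilon$ is also unchanged for a close approximation.

So we may assume $A=\mathbb C\langle x\rangle$. Treating the local factors of $B$ separately, we may assume that $B$ is local, that $\varphi$ lies in its maximal ideal, and that $\gamma\in\mathfrak m$.

### 4.2. Choices in characteristic zero, and reduction

**(a) An approximate idempotent.** Choose $z\in\mathfrak m$ prime to $\gamma$. Choose an affine étale chart $\operatorname{Spec}O'\to\operatorname{Spec}A[1/z]$ covering the generic points of $\{\gamma=0\}$, on each component of which $B'=B\otimes O'$ is a product of simple and double factors. We may assume that each $y$ has the same zeros as $\gamma$.

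Let $\sigma$ be the involution of $B'$ which is the identity on simple factors and sends $\zeta$ to $-\zeta$ on double factors. Its graph is cut out by an idempotent $\mathbf e'\in(B'\otimes_{O'}B')[1/\gamma]$, and
$$\sigma(b)=(1\otimes\operatorname{Tr})\bigl(\mathbf e'\cdot(1\otimes b)\bigr).$$
Along $\gamma=0$ the involution is intrinsic. So the class of $\mathbf e'$ modulo $\gamma(B'\otimes B')$ descends to $A[1/z]$. Hence there are $c_1\geq1$ and $\mathbf e\in z^{-c_1}(B\otimes_AB)[1/\gamma]$ with
$$\mathbf e-\mathbf e'\in\gamma\,(B'\otimes B').$$
Fix $C$ such that $\mathfrak m^{C}\subset(z^{c_1},\gamma)^2$.

**(b) A bound from derivatives.** The derivations $\gamma\partial_i$ preserve $B$. There is a constant $C'$ such that
$$h\in B,\quad\gamma\partial_1h,\ \gamma\partial_2h\in\mathfrak m^{C'}B\quad\Longrightarrow\quad h\in\mathbb C+\mathfrak m^{2C}B.$$
To see this, consider the kernels of $\gamma d:B/\mathfrak m^{s+1}B\to(B/\mathfrak m^sB)^2$. They form an inverse system of finite-dimensional spaces. Its limit is $\mathbb C$, since the completion of $B$ is reduced and local. The claim follows from the Mittag-Leffler property. It is a rank condition on finite matrices.

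**(c) A resolution.** Choose a projective, generically finite map $\rho:Y\to\operatorname{Spec}A$ from a regular surface dominating the blow-up of $\mathfrak m$. We require that the sheets of $B$ and the roots $\tau^{1/2m}$ be single-valued on $Y$. One root on each sheet gives a basis $\mathbf v_1,\dots,\mathbf v_d$ of $\rho^*V[1/\gamma]$.

We also require that the divisors of $\gamma$ and of the nonzero differences of the values of $\varphi$ together have simple normal crossings. Let $E$ be the closed fibre. The other components $D$ of $\{\gamma=0\}$ are then disjoint, and each meets $E$ transversally in one point.

**Reduction.** All these objects, and those listed in §4.1, are defined over an étale neighbourhood of the origin in $\mathbb A^2_R$. Here $R\subset\mathbb C$ is a finitely generated smooth $\mathbb Z$-algebra, which we localize as needed.

Let $p$ be a large prime which is congruent to $1$ modulo $4m$ and modulo every $4(k+2)$. Let $R\to\mathbb F=\overline{\mathbb F}_p$ be a homomorphism. The kernels of these homomorphisms are Zariski dense in $\operatorname{Spec}R$.

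Each homomorphism gives a datum over $\mathbb F[[x]]$, with the structures (a)–(c) and the same constants. By smoothness of $R$, the datum and its charts lift to $W_2(\mathbb F)[[x]]$. In §§4.3–4.5 we take $A=\mathbb F[[x]]$, and $\mathrm{Fr}$ denotes the absolute Frobenius.

### 4.3. A family over the projective line

For a double factor put
$$q=\frac{k(p-1)}{2(k+2)},\qquad f'=\zeta^{-(p-1)/2}f.$$
Then $q$ is even, $0<2q<p$, and $\nu\equiv q+\frac12\pmod p$. Moreover $w^q$ is a nonzero constant times $\zeta^{(p-1)/2}$. Put $\eta=1/\hbar$ and $\exp_p(T)=\sum_{i<p}T^i/i!$.

We define a vector bundle $\mathcal M\subset V[1/\gamma]\boxtimes\mathcal O_{\mathbb P^1}$ on $U\times\mathbb P^1$. It is the pull-back of $V$ off $\gamma=0$ and in the simple factors. In a double factor it is given as follows.

- **(I)** For $\hbar\ne\infty$, it is spanned by (2.2), with $\nu$ replaced by $q+\frac12$.
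- **(II)** For $\hbar\ne0$, it consists of the sections $gf'$, with $g$ regular, for which $g\exp_p(\eta w)$ is $\sigma$-invariant modulo $\zeta^{p-1}$.

Both lattices are locally free, with determinant generated by $f\wedge\zeta f$. For (I) this is (B2). For (II) it holds because the lattice is the kernel of a surjection onto $(\mathcal O/\zeta^{p-1})[\eta]$.

On the overlap, the generators in (I) are unit multiples of
$$\vartheta_q(\eta w)f'\qquad\text{and}\qquad\zeta w\,\vartheta_{q-1}(\eta w)f'.$$
By (B3) they satisfy (II). As the determinants agree, the two lattices coincide there.

Extend $\mathcal M$ by direct image to a reflexive sheaf on $\operatorname{Spec}A\times\mathbb P^1$. Its fibres $\mathcal M_0$ and $\mathcal M_\infty$ are torsion-free, and $\mathcal M_0\subset V$. Put
$$\delta=\operatorname{length}(V/\mathcal M_0).$$
On $U$ we have $\mathcal M/\hbar^r=M_r$ for $r\le p$. By (B1), $\mathcal M$ is stable under the $\nabla_i$ for $\hbar\neq\infty$. Lemma 3.1 gives
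$$\delta=-\epsilon\quad\text{in }\mathbb F.\tag{4.1}$$

The map $v\mapsto v^{\otimes p}/\tau^{(p-1)/2m}$ embeds $\mathrm{Fr}^*V$ in $V[1/\gamma]$. It fixes the roots of $\tau$, and it sends $f$ and $\zeta f$ to $f'$ and $\zeta^pf'$. By (II), it identifies $\mathrm{Fr}^*V$ with $\mathcal M_\infty$ over $U$. Hence $\mathcal M_\infty\subset\mathrm{Fr}^*V$.

### 4.4. The fibre at infinity

**Proposition 4.1.** $\mathcal M_\infty=\mathrm{Fr}^*V$.

*Proof.* Let $\bar B$ be the product of the double factors of $B'$, each taken modulo $\zeta^{p-1}$. We will construct $G\in1+\eta B[[\eta]]$ such that $G\exp_p(\eta w)$ is $\sigma$-invariant in $\bar B[[\eta]]$.

Let $B_2\subset\bar B$ be the subring generated by the images of $B$ and $\sigma(B)$. Put $\mathfrak a=\mathfrak m^{Cp}B_2$.

*Step 1: $\mathfrak a$ lies in the image of $B$.* Raising the congruence in (a) to the $p$-th power gives $\mathbf e^p-\mathbf e'\in\gamma^p(B'\otimes B')$. For $b\in B$, consider
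$$(1\otimes\operatorname{Tr})\bigl(z^{c_1p}\mathbf e^p\cdot(1\otimes b)\bigr)\in B[1/\gamma].$$
This element is congruent to $z^{c_1p}\sigma(b)$ modulo $\gamma^pB'$. In particular it has no poles, so it lies in $B$. Thus $z^{c_1p}B_2$ lies in the image of $B$. Finally, $\gamma^p\bar B=0$ and $\mathfrak m^{Cp}\subset(z^{c_1p},\gamma^p)$.

*Step 2: the lift modulo $p^2$.* Let $\Phi$ be the Frobenius lift of $W_2(\mathbb F)[[x]]$ with $\Phi(x_i)=x_i^p$. It extends uniquely to étale algebras. So it acts on the lifts of $O'$, $B[1/\gamma]$ and $B'[1/\gamma]$, and it commutes with $\sigma$.

In a double factor write $\Phi(y)=y^p+py_1$. Then $\Phi(\zeta)=\zeta^p(1+\frac k2py_1y^{-p})$, and so
$$\Phi(w)=\tfrac2{k+2}\,\zeta^p\bigl(y^p+\tfrac{k+2}2\,py_1\bigr).\tag{4.2}$$
Hence $\Phi(\varphi)$ has no poles, and $\Phi(\varphi)=\varphi^p+ph$ with $h\in B$. Differentiating gives
$$\partial_ih=x_i^{p-1}\xi_i^p-\varphi^{p-1}\xi_i.$$
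Since $\varphi^d\in\mathfrak mB$ and $p$ is large, (b) applies. After subtracting a constant from $h$, both $h$ and $\varphi^p$ lie in $\mathfrak m^{2C}B$.

*Step 3: Witt vectors.* Let $\mathbf g_1=(\varphi,h,0,\dots)\in W(B)$, and put
$$\Delta=\mathbf g_1-\sigma\mathbf g_1-2[w]\in W(B_2),$$
where $[w]$ is the Teichmüller representative. Then $\sigma\Delta=-\Delta$. We claim that all components of $\Delta$ lie in $\mathfrak a$.

First, $\Delta_0=\varphi-\sigma\varphi-2w=0$. Next, the ghost component of index one, computed in the lift modulo $p^2$, gives $p\Delta_1=2\Phi(w)-2w^p$. By (4.2) this vanishes modulo $\zeta^{p-1}$. The lift of $\bar B$ is flat over $\mathbb Z/p^2$, so $\Delta_1=0$.

For $i\ge2$, the component $\Delta_i$ is an isobaric polynomial of weight $p^i$ in $\varphi,\sigma\varphi$ (of weight $1$) and $h,\sigma h$ (of weight $p$). Each of its monomials contains at least $p-1$ factors from among $\varphi^p,\sigma\varphi^p,h,\sigma h$. Hence $\Delta_i\in\mathfrak m^{2C(p-1)}B_2\subset\mathfrak a$. This proves the claim.

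The vector $\Delta/2$ therefore also has components in $\mathfrak a$. By Step 1 it is the image of some $\mathbf g_2\in W(B)$. Then $\mathbf g=\mathbf g_1-\mathbf g_2$ satisfies $\mathbf g-\sigma\mathbf g=2[w]$ in $W(\bar B)$. Equivalently, $[w]-\mathbf g$ is $\sigma$-invariant.

Apply the homomorphism $(a_i)\mapsto\prod_i\mathrm{AH}(a_i\eta^{p^i})$ from Witt vectors under addition to power series under multiplication, where $\mathrm{AH}$ is the Artin–Hasse exponential. It sends $[w]$ to $\exp_p(\eta w)$, because $w^p=0$ in $\bar B$. The image $G$ of $-\mathbf g$ has the required property.

*Step 4: conclusion.* Let $v\in\mathrm{Fr}^*V$. By (II), $Gv$ defines a section of $\mathcal M/\eta^r$ over $U$ lifting $v$, for every $r$.

Let $H$ be the second local cohomology of $\mathcal M$ at the point $(\mathfrak m,\infty)$. It has finite length, since $\mathcal M$ is reflexive over a regular local ring of dimension three. The cokernel of $\mathcal M/\eta^r\to H^0(U,\mathcal M/\eta^r)$ is the $\eta^r$-torsion $H[\eta^r]$. Reduction modulo $\eta$ corresponds to multiplication $\eta^{r-1}:H[\eta^r]\to H[\eta]$, which is zero for large $r$. Hence $v\in\mathcal M_\infty$. ∎

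### 4.5. Comparing Chern numbers

**The local Chern number.** For a coherent sheaf $Q$ on $Y$ supported on $E$, let $[Q]_1$ be its $1$-cycle and put
$$\operatorname{ch}Q=\chi(Q)+\tfrac12K_Y\cdot[Q]_1.$$
This is additive. It equals the length for sheaves of finite length. By adjunction, $\operatorname{ch}\mathcal O_F=-F^2/2$ for an effective divisor $F$ supported on $E$. Checking on points and curves shows that $\mathrm{Fr}^*$ multiplies $\operatorname{ch}$ by $p^2$.

If $\mathfrak m\mathcal O_Y=\mathcal O(-F)$, the homology sheaves of $L\rho^*(A/\mathfrak m)$ are $\mathcal O_F$ and $\mathcal O_F(F)$. So
$$\operatorname{ch}L\rho^*(A/\mathfrak m)=-F^2=\deg\rho.$$

Two coherent sheaves $\mathcal P,\mathcal P'$ which are identified off $E$ have a difference class $[\mathcal P-\mathcal P']$ in the Grothendieck group of sheaves supported on $E$. The same holds on $Y\times\mathbb P^1$. There the derived restrictions of such a class to $0$ and $\infty$ agree.

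**The lattices along $D$.** Consider a double factor along a curve $D$, with sheets $l,l'$. The two coefficients of $f$ in the basis $\mathbf v_l,\mathbf v_{l'}$ differ by a $4m$-th root of unity. After rescaling $\mathbf v_{l'}$ by this root, which lies in $\mathbb F_p$, the vector $f$ is proportional to $(1,1)$.

Choose formal coordinates at $D\cap E$ in which $D=\{u=0\}$, $E=\{s=0\}$, and $w=u^as^b$ on the sheet $l$. Let $c=\frac12\operatorname{ord}_D\zeta$, which is the order of the pole of $f$. Along $D$, this factor of $\rho^*V$ is spanned by
$$u^{-c}(1,1)\qquad\text{and}\qquad u^c(1,-1).$$
For $\rho^*\mathrm{Fr}^*V$, replace $c$ by $pc$.

Let $V^\flat\subset\mathcal O_Y[1/\gamma]^d$ be the vector bundle which equals $\rho^*V$ off $E$ and equals $\mathcal O_Y^d$ at the generic points of $E$. Define
$$\epsilon'=\frac1{\deg\rho}\Bigl(\sum\frac{bc^2}a-\operatorname{ch}[\rho^*V-V^\flat]\Bigr).\tag{4.3}$$
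The sum runs over the curves $D$ and the double factors along them. This rational number is already defined in characteristic zero. It is built from orders of vanishing, intersection numbers and Euler characteristics. After localizing $R$, it is therefore the same for all our reductions.

**Proposition 4.2.** $\delta=(p^2-1)\epsilon'$.

*Proof.* Let $\mathcal M^\flat$ be the reflexive sheaf on $Y\times\mathbb P^1$ which equals $\rho^*\mathcal M$ off $E\times\mathbb P^1$ and equals $\mathcal O^d$ at the generic points of $E\times\mathbb P^1$. Then
$$\mathcal M_0^\flat\subset V^\flat,\qquad\mathcal M^\flat_\infty\subset\mathrm{Fr}^*V^\flat,$$
with equality away from the points $D\cap E$. We compute the colengths, one double factor at a time.

Put $\lambda=\eta s^b$. By (II), for $\lambda\ne\infty$ the lattice along $D$ is
$$\mathcal K_\lambda=\{u^{-pc}(g,g'):\ g\exp_p(\lambda u^a)\equiv g'\exp_p(-\lambda u^a)\bmod u^{2pc}\}.$$
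This is a family of $\mathbb F[[u]]$-lattices which involves $s$ only through $\lambda$. By (I) it extends to $\lambda=\infty$, where it is spanned by $u^{\mp c}(1,\pm1)$. So it defines a morphism from $\mathbb P^1_{\mathbb F}$ to a Grassmannian of subspaces of $(u^{-pc}\mathbb F[[u]]/u^{pc}\mathbb F[[u]])^2$.

Let $e$ be the degree of this morphism, and let $\sum_{i=0}^e\lambda^i\Pi_i$ be its Plücker vector. The family is equivariant when $u$ has weight $1$ and $\lambda$ has weight $-a$. Hence the weight of $\Pi_e$ exceeds that of $\Pi_0$ by $ae$.

Relative to the standard lattice, the lattice with exponents $(-c,c)$ has Plücker weight
$$\sum_{i=-c}^{-1}i-\sum_{i=0}^{c-1}i=-c^2.$$
At $\lambda=0$ the exponents are $(-pc,pc)$. Therefore
$$ae=(p^2-1)c^2.$$

Near $D\cap E$, the sheaf $\mathcal M^\flat$ corresponds to a saturated subsheaf of a trivial bundle on $\operatorname{Spec}\mathbb F[[s]]\times\mathbb P^1$. This subsheaf is locally free, being reflexive on a regular surface. Its Plücker vector has no divisorial zeros.

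Near $\eta=0$ that vector is $\sum(\eta s^b)^i\Pi_i$, which does not vanish. So the colength at infinity is zero. Near $\hbar=0$ it is $\sum\hbar^{e-i}s^{bi}\Pi_i$, which restricts to $s^{be}\Pi_e$. So the colength at zero is $be$.

Now restrict $[\rho^*\mathcal M-\mathcal M^\flat]$ to the two fibres. Here $\rho^*\mathcal M=L\rho^*\mathcal M$, because $\mathcal M$ has projective dimension at most one and $\rho$ is dominant. Write $\kappa=\operatorname{ch}[\rho^*V-V^\flat]$. At $\hbar=0$ we obtain
$$\kappa-\delta\deg\rho+\sum be.$$
At $\hbar=\infty$ we obtain $p^2\kappa$, by Proposition 4.1. Equating the two gives the result. ∎

### 4.6. End of the proof

By (4.1) and Proposition 4.2, $\epsilon$ and $\epsilon'$ have the same image at a Zariski dense set of points of $\operatorname{Spec}R$. Hence
$$\epsilon=\epsilon'=\frac{\delta}{p^2-1}\ge0.\tag{4.4}$$

Suppose that $\epsilon=0$. Then $\delta=0$ for every reduction, so $\mathcal M$ is locally free along $\hbar=0$. For $p>r_0$, the reduction of $M_{r_0+1}$ is therefore free, and the reduction of $o_{r_0}$ vanishes. By density $o_{r_0}=0$, a contradiction. This proves Theorem C. ∎

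## 5. Proofs of the main theorems

### Proof of Theorem B

Coherence of $\mathcal F$ was shown in §2.3. We work locally, with the notation of that section. Let $M_r$ now denote $\pi_*(\mathcal L_\ell(0)/\hbar^r)$ on $\Omega\setminus Z$, and put $\widehat M=\varprojlim M_r$. Let $B$ be the reflexive hull of $\pi_*\mathcal O_\Lambda$.

Reflexive sheaves on a manifold are locally free outside codimension three. So there is an analytic subset $Z_3\subset Z$, of codimension at least three in $\Omega$, outside which $B$ and $V$ are locally free and $Z$ is smooth of codimension two.

Near a point of $Z\setminus Z_3$ choose coordinates with $Z=\{x_1=x_2=0\}$. On a general slice $(x_3,\dots,x_n)=\text{const}$, the quadruple $(B,\varphi,V,\tau)$ restricts to a datum over $\mathbb C\{x_1,x_2\}$. Indeed, the conditions on a datum concern only local degrees, invertibility and orders of vanishing, so they can be checked in the analytic topology. By §2.3, the bundles attached to this datum are the restrictions of the $M_r$. Consider the condition

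> $(*)$ near each point of $Z\setminus Z_3$, we have $\epsilon=0$ for a dense set of slices.

**(2) implies $(*)$.** Near a general point of $Z$, the direct image of a first-order deformation is a free $\mathcal O[\hbar]/\hbar^2$-module. The operators $\hbar\partial_i$ act on it as $\theta_i+\hbar(\partial_i+a_i)$, and they commute. Hence
$$\partial_1\theta_2-\partial_2\theta_1=[\theta_2,a_1]-[\theta_1,a_2].$$
By (3.2), $\epsilon=0$.

**(1) implies $(*)$.** Work on a small polydisc around a point of $Z\setminus Z_3$. Choose a lattice in the extension which contains $\mathcal L_\ell(0)$ over some point outside $Z$. Let $\mathcal N$ be the completion of its direct image. It is $\mathcal O[[\hbar]]$-coherent by (Q2).

The $\hbar$-order of a section of $\widehat M[1/\hbar]$ is locally constant. So $\mathcal N\subset\hbar^{-a}\widehat M$ off $Z$, for some $a\ge0$. If $a>0$, the leading coefficient defines a map $\mathcal N\to V$, which extends across $Z$. Replace $\mathcal N$ by its kernel.

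After $a$ steps we have $\mathcal N\subset\widehat M$, with equality generically along $\hbar=0$ and after inverting $\hbar$. The double dual $\mathcal N^{**}$ therefore equals $\widehat M$ off $Z$. It is stable under the $\hbar\partial_i$, and $\mathcal N^{**}/\hbar$ embeds in $V$.

By generic flatness, the restriction of $\mathcal N^{**}/\hbar^2$ to a general slice satisfies the hypotheses of Lemma 3.1. That lemma gives $\epsilon\le0$, and Theorem C gives $\epsilon\ge0$.

**$(*)$ implies all the assertions.** On a polydisc $\Omega'$ around a point of $Z\setminus Z_3$, suppose that $M_r$ is free. The obstruction to lifting a basis to $M_{r+1}$ lies in $H^1(\Omega'\setminus Z,\mathcal O)^{d\times d}$. It is a matrix of Laurent series in negative powers of both $x_1$ and $x_2$, with coefficients holomorphic in the other variables. By Theorem C it vanishes on a dense set of slices, so it vanishes. Thus the $M_r$ extend, compatibly and as locally free modules, to $\Omega\setminus Z_3$.

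Now let $\Omega'$ be any polydisc on which $V$ is free. By Scheja's theorem, $H^1(\Omega'\setminus Z_3,\mathcal O)=0$. So a basis of $V$ lifts successively to all the $M_r$, and $\widehat M$ is free on $\Omega'\setminus Z$. By (Q3), $\pi_*\mathcal L_\ell(0)$ extends to a locally free $\mathcal A$-module $\mathcal V$ on $\Omega'$. The actions of $t$ and $\hbar\partial_i$ extend to $\mathcal V$ by Hartogs' theorem.

Let $N$ be the quotient of $\mathcal E(0)\otimes_{\mathcal A}\mathcal V$ by the relations $P\otimes v=1\otimes Pv$, where $P\in\{t,\hbar\partial_1,\dots,\hbar\partial_n\}$ and $v$ runs over a local basis. It is coherent. Modulo $\hbar$ this is the standard presentation of $\mathcal F$ in terms of $V$, so $N/\hbar N=\mathcal F$.

The natural map $N\to j_*\mathcal L_\ell(0)$ is injective modulo $\hbar$, hence injective as in Lemma 2.2. It is surjective because the target has direct image $\mathcal V$. So $j_*\mathcal L_\ell(0)$ is a coherent lattice with reduction $\mathcal F$ wherever $V$ is locally free.

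This proves (2). Centring the chart at a Cohen–Macaulay point of $\mathcal F$ proves the statement about lattices. The remaining locus has codimension at least three. So (Q4) shows that $j_*\mathcal L_\ell$ is holonomic and good, which proves (1). ∎

### Proof of Theorem A

Let $\varsigma$ be a local generator of $\omega^{[m]}$. On $\Lambda^\circ$ it determines a twisted local system $\ell$ such that $\ell^{\otimes2m}$ is trivial and $\omega^{1/2}\otimes\ell$ is freely generated by $f=\varsigma^{1/2m}$. Since $\Lambda$ is $S_2$, we have $\mathcal F=\mathcal O_\Lambda f$. We show that $\mathcal F$ deforms to first order.

Put $\mathcal R=\mathcal E(0)/\hbar^2$, and let $\mathcal I$ be the ideal of $\Lambda$. Let $P\in\mathcal R$ have symbol in $\mathcal I$. For a local lift $\tilde f$ of $f$ to $\mathcal L_\ell(0)/\hbar^2$ on $\Lambda^\circ$, write
$$P\tilde f=\hbar\,\mu(P)f.$$
The function $\mu(P)$ does not depend on the lift. So it is a section of $j_*\mathcal O_{\Lambda^\circ}=\mathcal O_\Lambda$.

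The kernel $\mathcal J$ of $\mu$ is a left ideal. Since $\mu(\hbar a)=a|_\Lambda$, the map $\mathcal J\to\mathcal I$ is surjective and $\mathcal J\cap\hbar\mathcal R=\hbar\mathcal I$. Therefore $\mathcal R/\mathcal J$ is a first-order deformation of $\mathcal F$, and Theorem B applies.

On overlaps, the chosen $2m$-th roots of the transition functions give isomorphisms between the local systems $\ell$. Their coboundary is the cocycle defining $\mathbb C_{\sqrt\omega}$. So the modules $j_*\mathcal L_\ell$, with their canonical lattices, glue to the required twisted module. ∎

### Proof of the Corollary

A complete intersection is Gorenstein. By Theorem A there is locally a left ideal $\mathcal J\subset\mathcal W(0)$ such that $\mathcal W(0)/\mathcal J$ has no $\hbar$-torsion and reduces to $\mathcal O_\Lambda$. Lift the $f_i$ to elements $F_i\in\mathcal J$. They generate $\mathcal J$ by Nakayama's lemma, and $[F_i,F_j]\in\mathcal J\cap\hbar\mathcal W(0)=\hbar\mathcal J$. ∎

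## 6. Cones and sharpness

Let $\Lambda\subset\mathbb C^4$ be a Lagrangian cone satisfying (D), and take $\pi$ as in Lemma 2.1. Then $\varphi$ is homogeneous of degree two. The module $V$ is graded, with $\tau$ in degree zero. Let $\mu_1,\dots,\mu_d\in\mathbb Q$ be the degrees of a homogeneous basis.

By the description of the lattices in §4.5, the determinant of this basis with respect to $\mathbf v_1,\dots,\mathbf v_d$ has no zeros or poles off the origin. Hence $\sum\mu_i=0$.

**Proposition 6.1.** *Summing over the double factors along all branch lines,*
$$\epsilon=\sum\frac{k^2}{4(k+2)}-\frac12\sum_i\mu_i^2.$$

*Proof.* Take for $Y$ the total space of a line bundle over a curve, finite over the blow-up of $\mathbb C^2$. Let $e_0$ be its ramification index along $E$, and let $e_D$ be its ramification index along $D$. Then
$$a=\tfrac{k+2}2e_D,\qquad b=2e_0,\qquad c=\tfrac k4e_D.$$
The sum of $e_0e_D$ over the curves above a given line is $\deg\rho$. By homogeneity, $V^\flat=\bigoplus\mathcal O(e_0\mu_iE)$ in the chosen basis of $\rho^*V$. Also $(e_0E)^2=-\deg\rho$. Now apply (4.3) and (4.4). ∎

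As a check, take $\{x_1\xi_1=x_2\xi_2=0\}$ with $\mathcal F=\mathcal O_\Lambda$. There are four factors with $k=2$, and $\mu=(-1,0,0,1)$. So $\epsilon=1-1=0$, as Theorem A requires.

For the cone over a smooth Legendrian curve in $\mathbb P^3$ of degree $d$ and genus $g$, there are $2d+2g-2$ double factors, all with $k=1$. We conclude that
$$\sum\mu_i^2\le\frac{d+g-1}3,$$
*with equality if and only if $\mathcal L_\ell$ extends across the vertex.*

Smooth rational Legendrian curves exist in every degree $d\ge3$. An example is $(1:s:s^{d-1}:s^d)$, for the symplectic form $(d-2)\,dz_0\wedge dz_3-d\cdot dz_1\wedge dz_2$.

For such a curve, $\Lambda^\circ$ has fundamental group $\mathbb Z/d$. By [DS, Corollary 9.2], every simple module on $\Lambda^\circ$ is therefore of the form $\mathcal L_\ell$. The corresponding line bundles are the pull-backs of $\mathcal O_{\mathbb P^1}(a-1)$, for $0\le a<d$. The module $V$ has $a$ generators in one degree and $d-a$ in the next. So
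$$\epsilon=\frac{d-1}6-\frac{a(d-a)}{2d}.$$
This vanishes exactly for $(d,a)=(3,1),(3,2),(4,2)$. We draw two conclusions.

- For $d\ge5$, no holonomic module supported on the cone is simple along its smooth locus, even near the vertex. No twist on $\Lambda$ can change this, since twists are locally trivial. So the $\mathbb Q$-Gorenstein hypothesis in Theorem A cannot be dropped. Nor can it be imposed only on the normalization, which here is a quotient singularity.
- For $d=3$ the cone is normal and Cohen–Macaulay. The case $a=1$ is the module of Theorem A. The case $a=0$ is a square root of the canonical bundle of $\Lambda^\circ$. It has $\epsilon=1/3$, so its quantization does not extend. In particular, the extension to normal Lagrangians proposed in [BGKP, Remark 1.1.5] needs an additional hypothesis.

## References

- [Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).
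- [Ba] V. Baranovsky, *Chern classes of quantizable coisotropic bundles*, arXiv:2104.00810.
- [BC] V. Baranovsky, T. Chen, *Quantization of vector bundles on Lagrangian subvarieties*, arXiv:1701.01542.
- [BGKP] V. Baranovsky, V. Ginzburg, D. Kaledin, J. Pecharich, *Quantization of line bundles on Lagrangian subvarieties*, arXiv:1403.3493.
- [BKTV] E. Bogdanova, D. Kubrak, R. Travkin, V. Vologodsky, *The canonical twistor quantization of symplectic varieties in characteristic p*, arXiv:2211.17261.
- [CV] Y. Colin de Verdière, *Singular Lagrangian manifolds and semiclassical analysis*, Duke Math. J. 116 (2003).
- [DK] A. D'Agnolo, M. Kashiwara, *On quantization of complex symplectic manifolds*, arXiv:1008.5273.
- [DS] A. D'Agnolo, P. Schapira, *Quantization of complex Lagrangian submanifolds*, Adv. Math. 213 (2007).
- [Do] C. Dodd, *The p-cycle of holonomic D-modules and quantization of exact algebraic Lagrangians*, arXiv:1510.05734.
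- [GS] M. Garay, D. van Straten, *Classical and quantum integrability*, arXiv:0802.1647.
- [Ka] M. Kashiwara, *Quantization of contact manifolds*, Publ. RIMS 32 (1996).
- [KK] M. Kashiwara, T. Kawai, *On holonomic systems of microdifferential equations III*, Publ. RIMS 17 (1981).
- [KV] M. Kashiwara, K. Vilonen, *Microdifferential systems and the codimension-three conjecture*, Ann. of Math. 180 (2014); arXiv:1209.5124.
- [Ko] M. Kontsevich, *Holonomic D-modules and positive characteristic*, arXiv:1010.2908.
- [La] A. Langer, *Bogomolov's inequality for Higgs sheaves in positive characteristic*, Invent. Math. 199 (2015).
- [LSZ] G. Lan, M. Sheng, K. Zuo, *Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups*, J. Eur. Math. Soc. 21 (2019).
- [LY] I. Losev, S. Yu, *On Harish-Chandra modules over quantizations of nilpotent orbits*, arXiv:2309.11191.
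- [MSY] D. Maulik, J. Shen, Q. Yin, *Multiplicative decomposition theorem via deformation quantizations*, arXiv:2612.10076.
- [OV] A. Ogus, V. Vologodsky, *Nonabelian Hodge theory in characteristic p*, Publ. Math. IHÉS 106 (2007).
- [PS] P. Polesello, P. Schapira, *Stacks of quantization-deformation modules on complex symplectic manifolds*, Int. Math. Res. Not. 2004, no. 49.
- [Pr] J. P. Pridham, *Quantisation of derived Lagrangians*, arXiv:1607.01000.
- [SKK] M. Sato, T. Kawai, M. Kashiwara, *Microfunctions and pseudo-differential equations*, Lecture Notes in Math. 287 (1973).
- [Wa] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge, 1944.
- [Yu] S. Yu, *Special unipotent representations and the coadjoint orbit method*, arXiv:2607.20144.
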